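# The Erdős–Szekeres conjecture up to a quasi-polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of $2^{n+O(\log^3 n)}$ points in general position in the plane contains $n$ points in convex position. The best previous bound was $2^{n+O(n^{1/3})}$. More generally, every set of $\ell\cdot 2^{n+O(\log^3 n)}$ points contains $\ell$ collinear points or $n$ points in convex position. The linear dependence on $\ell$ is optimal. The proof is elementary and self-contained.

## 1. Introduction

A finite planar set is in *convex position* if each of its points is a vertex of its convex hull. Let $ES(n)$ be the least $N$ such that any $N$ points in the plane, no three collinear, include $n$ points in convex position. Logarithms are to base 2.

Erdős and Szekeres [5] proved that $ES(n)\le\binom{2n-4}{n-2}+1$ and conjectured that $ES(n)=2^{n-2}+1$. They later proved the conjectured lower bound [6]. The upper bound remained $4^{n-o(n)}$ until the work of Suk, and has since developed as follows.

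| Source | Upper bound on $ES(n)$ |
|---|---|
| Suk [11] | $2^{n+O(n^{2/3}\log n)}$ |
| Holmsen, Mojarrad, Pach and Tardos [7] | $2^{n+O(\sqrt{n\log n})}$ |
| Hu, Shao and Shen [8] | $2^{n+O(n^{1/3})}$ |

We replace the power of $n$ in the error term by a power of $\log n$.

**Theorem A.** *There is an absolute constant $C$ such that $ES(n)\le 2^{n+C\log^3 n}$ for all $n\ge3$.*

Equivalently, any $N$ points in general position include $\log N-O((\log\log N)^3)$ points in convex position. The exact conjecture remains open.

The proof also handles collinear points. Let $ES_\ell(n)$ be the least $N$ such that any $N$ points in the plane include $\ell$ collinear points or $n$ points in convex position. Conlon, Fox, He, Mubayi, Suk and Verstraëte [3] gave the bounds
$$\Omega(\ell\, 2^{n})\le ES_\ell(n)\le \ell^2\,2^{n+O(\sqrt{n\log n})}$$
and asked for the correct dependence on $\ell$.

**Theorem B.** *There is an absolute constant $C$ such that $ES_\ell(n)\le \ell\cdot 2^{n+C\log^3 n}$ for all $\ell,n\ge3$.*

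This determines $ES_\ell(n)$ up to a factor that is quasi-polynomial in $n$ and independent of $\ell$. Theorem A is the case $\ell=3$. Section 8 extends Theorem A to pseudo-configurations.

### Outline and credits

We use a structure called a *clock of period $M$*. It assigns to each point a monotone curve, and distinct points receive curves that round to distinct lattice paths of length $M$. A set with a clock of period $M$ therefore has at most $(M+1)2^M$ points. This is a flexible form of the encoding of Moshkovitz and Shapira [9], versions of which appear in [2, 3, 8]. Cups and caps give period $2n$, and we want period $n+O(\log n)$.

Like Hu, Shao and Shen [8], we repeatedly reduce the excess $M-n$ by a constant factor. As in [8, 11], the gain comes from joining two convex chains into a polygon. In [8], each step passes to a single family of pairwise close paths, and the cost of selecting that family produces the term $n^{1/3}$.

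We make no such selection. We split the points into blocks, possibly exponentially many, each with its own clock of smaller period. We maintain that *the curve of a point nearly determines its block*. There are three ingredients.

1. The pairs of points can be sorted into homogeneous rectangles by $O(\log n)$ comparisons. If such a rectangle contains two points with close, typical curves, one of its sides splits into few sets of smaller period (Sections 3 and 5).
2. Consequently, the set has a partition into sets of smaller period in which any family of close curves meets only $2^{O(\log^2n)}$ parts (Section 4).
3. The new clocks can be adjusted so that the new curve, together with $O(\log^2 n)$ bits, approximately determines the old curve (Section 6).

There are $O(\log n)$ rounds, which gives the error $O(\log^3n)$.

The two sides of a homogeneous rectangle are mutually avoiding in the sense of Aronov et al. [1]. The simultaneous binary search in Lemma 7 is in the spirit of the bridge-finding procedure of Overmars and van Leeuwen [10].

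## 2. Clocks

Fix $n,\ell\ge3$ and a finite set $P$ with no $\ell$ collinear points and no $n$ points in convex position. All point sets below are subsets of $P$. Put
$$D=4\lceil 2\log(2n+1)\rceil,\qquad k=200(D+1).$$

Rotate the plane so that no two points of $P$ have the same height. A real number $\theta$ is a *direction* of the ordered pair $(p,q)$ if $q-p$ is a positive multiple of $(\cos\theta,\sin\theta)$. If $p$ is lower than $q$, let $\theta_{pq}$ be the direction of $(p,q)$ in $(0,\pi)$. A real number is *generic* if it is not a direction of any pair in $P$. We use two elementary facts.

**(G1)** For generic $\gamma$, write $p<_\gamma q$ if $(p,q)$ has a direction in $(\gamma,\gamma+\pi)$. This is a linear order, induced by a linear functional. A set is in convex position if each of its points is its first point in some such order.

**(G2)** Let $\gamma$ be a direction of $(p,p')$, and let $q$ lie strictly to the left of the directed line $pp'$. Then $(p,q)$ and $(p',q)$ both have directions in $(\gamma,\gamma+\pi)$, the first smaller than the second.

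**Lemma 1.** *If a closed polygonal line has $m\ge2$ edges with successive directions $\gamma_1<\dots<\gamma_m<\gamma_1+2\pi$, then its $m$ vertices are distinct and in convex position.*

*Proof.* Extend the directions by $\gamma_{i+m}=\gamma_i+2\pi$. Let $v$ be the vertex between edges $i$ and $i+1$, and choose a generic $\gamma\in(\gamma_i,\gamma_{i+1})$. Starting from $v$, the line first ascends in $<_\gamma$ and then descends back to $v$. So all other terms of the vertex sequence come strictly after $v$. Apply (G1). ∎

**Definition.** Let $M$ be a positive integer. A *clock of period $M$* on $X$ is a family $(\phi_p)_{p\in X}$ of continuous nondecreasing functions $\mathbb R\to\mathbb R$ such that $\phi_p(0)=0$, $\phi_p(\theta+2\pi)=\phi_p(\theta)+M$, and
$$\phi_q(\theta)\ge\phi_p(\theta)+1\quad\text{whenever $\theta$ is a direction of $(p,q)$.}\tag{1}$$

Clocks restrict to subsets, and a single point has a clock of every period. By (1), a set with a clock of period $M$ has at most $M+1$ points on any line.

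A *weak clock of period $M$* is a family of nondecreasing functions $f_p:\mathbb R\to\mathbb Z$ such that $0\le f_p(0)\le M$, $f_p(\theta+2\pi)=f_p(\theta)+M$, and the one-sided limits satisfy
$$f_q(\theta+)\ge f_p(\theta-)+1\quad\text{whenever $\theta$ is a direction of $(p,q)$.}\tag{2}$$

**Lemma 2.** *Suppose $X$ has a weak clock of period $M$ and at most $\lambda$ points on any line. Then $X$ can be partitioned into at most $2\lambda(M+1)^2$ sets, each with a clock of period $M$.*

*Proof.* Each $f_p$ has at most $M$ jumps modulo $2\pi$. Draw an arc from $p$ to $q$ if the line $pq$ is parallel to $(\cos\theta,\sin\theta)$ for some jump $\theta$ of $f_p$. All outdegrees are at most $M(\lambda-1)$. So every subgraph of the underlying graph has average degree at most $2M(\lambda-1)$, and the graph has a proper colouring with $2M\lambda$ colours.

Refine the colour classes by the value of $f_p(0)$, and subtract that value from $f_p$. If $p,q$ are in one class, then $f_p$ and $f_q$ are continuous at the directions of $(p,q)$, so (2) becomes (1). Let $\phi_p$ agree with $f_p$ at all directions of pairs in $P$ and at all multiples of $2\pi$, and be linear in between. ∎

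**Corollary 3.** *$P$ can be partitioned into at most $2\ell(2n+1)^2$ sets, each with a clock of period $2n$.*

*Proof.* For $\theta\in[0,\pi)$, let $f_p(\theta)$ be the largest number of edges in a path in $P$ that ends at $p$ and has strictly increasing directions in $(0,\theta]$. For $\theta\in[\pi,2\pi)$, let $f_p(\theta)$ be $n$ plus the corresponding number for $(\pi,\theta]$.

Closing such a path and applying Lemma 1 shows that it has fewer than $n$ edges. Hence the rule $f_p(\theta+2\pi)=f_p(\theta)+2n$ extends $f_p$ to a nondecreasing function. Appending an edge to a longest path proves (2). Now apply Lemma 2. ∎

### Curves, distance and codes

Let $\phi_p$ belong to a clock of period $M$. The *curve* of $p$ is
$$\{(\phi_p(\theta),\phi_p(\theta+\pi)):\theta\in\mathbb R\}.$$
For each real $t$, it contains exactly one point $(x_p(t),y_p(t))$ with coordinate sum $t$. The functions $x_p$ and $y_p$ are nondecreasing, and hence 1-Lipschitz. They satisfy
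$$x_p(t+M)=y_p(t),\qquad y_p(t+M)=x_p(t)+M,\qquad \tfrac{t-M}2\le x_p(t)\le\tfrac t2 .\tag{3}$$
In particular, for a given $t$ there are at most $M+1$ possible values of $\lfloor x_p(t)\rfloor$.

Define
$$d(p,q)=\max_t|x_p(t)-x_q(t)|.$$
The function $|x_p-x_q|=|y_p-y_q|$ is $M$-periodic, so the maximum exists. This pseudometric makes sense even when $\phi_p$ and $\phi_q$ belong to different clocks of the same period. From now on, distances and diameters are measured in this way, never in the Euclidean metric.

The *code* of $p$ is the sequence $(\lfloor x_p(t)\rfloor)_{t=0,1,\dots,M}$. Its increments are $0$ or $1$, so there are at most $(M+1)2^M$ codes.

**Lemma 4.**

(a) *For all $\theta,\theta'$,*
$$\min\{\phi_q(\theta')-\phi_p(\theta),\ \phi_p(\theta+\pi)-\phi_q(\theta'+\pi)\}\le d(p,q).$$

(b) *Points with the same code are at distance less than $1$.*

(c) *Distinct points of one clock have distinct codes. So a set with a clock of period $M$ has at most $(M+1)2^M$ points.*

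*Proof.* (a) Let $t=\phi_p(\theta)+\phi_p(\theta+\pi)$ and $t'=\phi_q(\theta')+\phi_q(\theta'+\pi)$. If $t\ge t'$, the first term is at most $x_q(t)-x_p(t)$. Otherwise the second term is at most $y_p(t)-y_q(t)$.

(b) Consider the interval $[t,t+1]$ for an integer $0\le t<M$. If the code entries at its ends are $c,c$, then $x_p$ and $x_q$ stay in $[c,c+1)$ on this interval. If they are $c,c+1$, then $y_p$ and $y_q$ stay in $(t-c-1,t-c]$.

(c) If $\theta$ is a direction of $(p,q)$, then $\theta+\pi$ is a direction of $(q,p)$. So (1) and (a) give $d(p,q)\ge1$. ∎

## 3. Homogeneous rectangles

In Sections 3 and 4, $X$ is a set with a fixed clock of period $M\le 2n$. The *state* of $p$ at $\theta$ is
$$\sigma_p(\theta)=\big(\lfloor\phi_p(\theta)\rfloor,\lfloor\phi_p(\theta+\pi)\rfloor\big).$$
If $p$ is lower than $q$, with $\sigma_p(\theta_{pq})=(u,v)$ and $\sigma_q(\theta_{pq})=(u',v')$, define their *gap* to be
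$$g(p,q)=(u'-u)+(v-v').$$

A *rectangle* is a pair $(A,B)$ of subsets of $X$ such that every point of $A$ is lower than every point of $B$. The side $A$ is *settled* if $\sigma_p(\theta_{pq})$ is the same for all $(p,q)\in A\times B$. The side $B$ is *settled* if $\sigma_q(\theta_{pq})$ is the same for all these pairs. The rectangle is *homogeneous* if both sides are settled. All pairs in a homogeneous rectangle have the same gap.

**Lemma 5.** *If $A$ is settled, then every line through two points of $A$ has all of $B$ strictly on one side. The same holds with $A$ and $B$ interchanged.*

*Proof.* Let the line through $p,p'\in A$ have direction $\gamma\in(0,\pi)$. If the conclusion fails, there are $q,q'\in B$, possibly equal, with
$$\theta_{pq}\le\gamma\le\theta_{pq'}\quad\text{and}\quad\theta_{p'q}\le\gamma\le\theta_{p'q'}.$$
States are coordinatewise nondecreasing in the direction, so $\sigma_p(\gamma)$ and $\sigma_{p'}(\gamma)$ both equal the common state of $A$. This contradicts (1). The proof for $B$ is the same. ∎

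**Lemma 6.** *Let $(A,B)$ be a homogeneous rectangle with nonempty sides and gap $g$. Let $M'$ be an integer with $(M+n+g)/2\le M'\le M$. Then $A$ or $B$ can be partitioned into at most $2(M+1)^3$ sets, each with a clock of period $M'$.*

*Proof.* Let $(u,v)$ and $(u',v')$ be the common states of $A$ and $B$. Call an ordered pair of distinct points in one side *outer* if the other side lies to its left, and *inner* if the other side lies to its right. By Lemma 5 there are no other cases.

By (G2), such a pair has a direction in the interval shown below. For a pair in $A$, the point $p$ is either endpoint and $q\in B$ is arbitrary. For a pair in $B$, the point $q$ is either endpoint and $p\in A$ is arbitrary.

| | outer | inner |
|---|---|---|
| pair in $A$ | $(\theta_{pq}-\pi,\theta_{pq})$ | $(\theta_{pq},\theta_{pq}+\pi)$ |
| pair in $B$ | $(\theta_{pq},\theta_{pq}+\pi)$ | $(\theta_{pq}-\pi,\theta_{pq})$ |

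Intervals of the form $(\theta_{pq}-\pi,\theta_{pq})$ lie in $(-\pi,\pi)$, and the others lie in $(0,2\pi)$. So this representative of the direction does not depend on the choice of $p$ and $q$. We always use it.

An *outer chain* is a path in one side whose edges are outer and have strictly increasing directions. A single point is allowed. Let $p_0\dots p_a$ and $q_0\dots q_b$ be longest outer chains in $A$ and $B$, with directions $\gamma_i$ and $\delta_i$. Then
$$\theta_{p_0q_b}-\pi<\gamma_1<\dots<\gamma_a<\theta_{p_aq_0}<\delta_1<\dots<\delta_b<\theta_{p_0q_b}+\pi,$$
also when $a=0$ or $b=0$. Lemma 1, applied to the closed line $q_bp_0\dots p_aq_0\dots q_b$, gives $a+b+2<n$. Put
$$M_A=a+v-u,\qquad M_B=b+M+u'-v'.$$
Then $M_A+M_B=a+b+M+g<2M'$, so $M_A\le M'$ or $M_B\le M'$.

For $z\in A\cup B$, let $c_z(\theta)$ be the largest number of edges in an outer chain that ends at $z$ and has all directions at most $\theta$.

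If $M_A\le M'$, then for $p\in A$ put $\beta_p=\theta_{pq_0}$ and
$$f_p(\theta)=\begin{cases}c_p(\theta),&\beta_p-\pi\le\theta<\beta_p,\\ a+\lfloor\phi_p(\theta)\rfloor-u,&\beta_p\le\theta<\beta_p+\pi.\end{cases}$$
Otherwise, for $q\in B$ put $\beta_q=\theta_{p_0q}$ and
$$f_q(\theta)=\begin{cases}M+\lfloor\phi_q(\theta)\rfloor-v',&\beta_q-\pi\le\theta<\beta_q,\\ M+u'-v'+c_q(\theta),&\beta_q\le\theta<\beta_q+\pi.\end{cases}$$
In either case, each function is nondecreasing and takes values in $[0,M']$, on a half-open interval of length $2\pi$ containing $0$. Extend it by $f(\theta+2\pi)=f(\theta)+M'$.

By the table, the direction of an outer pair is interior to the range where $c$ is used, for both endpoints. Appending an edge then gives (2). The direction of an inner pair is interior to the range where $\phi$ is used, for both endpoints, and (2) follows from (1).

So one side has a weak clock of period $M'$. Apply Lemma 2 with $\lambda=M+1$. ∎

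A linear order on $A\cup B$ *separates* a subrectangle $(A',B')$ if one of $A',B'$ entirely precedes the other. Define *depth* recursively.

- A homogeneous rectangle has depth $0$. This includes rectangles with an empty side.
- A rectangle has depth at most $m+1$ if there is a linear order on its points such that every subrectangle it separates has depth at most $m$.

Passing to a subrectangle does not increase depth.

**Lemma 7.** *Every rectangle has depth at most $D$.*

*Proof.* For $\theta\in(0,\pi)$, put
$$S_p(\theta)=(M+1)\lfloor\phi_p(\theta)\rfloor+\lfloor\phi_p(\theta+\pi)\rfloor.$$
This integer lies in $[0,(M+1)^2)$, is nondecreasing in $\theta$, and determines $\sigma_p(\theta)$.

Call $(A,B)$ an *$(i,j)$-rectangle* if, over all $(p,q)\in A\times B$, the values $S_p(\theta_{pq})$ lie in a range of $2^i$ consecutive integers and the values $S_q(\theta_{pq})$ lie in a range of $2^j$ consecutive integers. Every rectangle is a $(D/4,D/4)$-rectangle. We show by induction on $i+j$ that an $(i,j)$-rectangle has depth at most $2(i+j)$. This is clear for $i=j=0$, and we may ignore rectangles with an empty side.

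If $i\ge1$, choose for each $p\in A$ a generic threshold $\alpha_p\in(0,\pi)$ such that $S_p(\theta_{pq})$ is in the upper half of its range exactly when $\theta_{pq}>\alpha_p$. If $j\ge1$, choose thresholds $\beta_q$ for $q\in B$ in the same way.

Suppose $i,j\ge1$. Order $A\cup B$ by thresholds, breaking ties arbitrarily. For each separated subrectangle there is a generic $\gamma\in(0,\pi)$ such that either $\alpha_p\le\gamma\le\beta_q$ throughout it, or $\beta_q\le\gamma\le\alpha_p$ throughout it. Order that subrectangle by $<_\gamma$. In any subrectangle separated by this second order, either all $\theta_{pq}>\gamma$ or all $\theta_{pq}<\gamma$. In each of the four cases, one of the two ranges is halved, and induction applies.

Suppose $i=0<j$. Then $A$ is settled. By Lemma 5 and (G2), ordering $A$ by $\theta_{pq}$ gives the same strict order for every $q\in B$. Insert each $q$ into this order between $\{p:\theta_{pq}<\beta_q\}$ and the rest of $A$. Every separated subrectangle is then a $(0,j-1)$-rectangle. The case $j=0<i$ is symmetric. ∎

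## 4. A partition with few parts locally

Fix a real $\rho>0$ and a positive integer $M'$. The *cost* of $Z\subseteq X$ is the least $T$ for which $Z$ has a partition such that

- each part has some clock of period $M'$, and
- every subset of $X$ of diameter at most $\rho$ meets at most $T$ parts.

Diameters are measured using the original clock on $X$. The total number of parts is not restricted.

Cost is monotone under inclusion and subadditive under unions. Moreover, if several sets are pairwise more than $\rho$ apart, the cost of their union is at most the *maximum* of their costs.

**Lemma 8.** *Let $R=(D+1)\rho$ and $T\ge1$. Suppose that whenever a homogeneous rectangle $(A,B)$ has a pair in $A\times B$ at distance at most $R$, one of its sides has cost at most $T$. Then $X$ has cost at most $T(6n)^{D+1}$.*

*Proof.* Put $h=3n$. By Lemma 4, $|X|\le(2n+1)4^n\le2^h$.

For a linearly ordered set $U\subseteq X$, let $\mathcal D_0=\{U\}$. Obtain $\mathcal D_{j+1}$ by cutting every interval in $\mathcal D_j$ into two intervals whose sizes differ by at most one. Members of $\mathcal D_h$ have at most one point.

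**Claim.** *If $(A,B)$ has depth at most $m$, where $m\le D$, then some $Z\subseteq A\cup B$ of cost at most $T(2h)^m$ contains a point of every pair in $A\times B$ at distance at most $R-m\rho$.*

We use induction on $m$. For $m=0$, take a side given by the hypothesis, or the empty set if there is no such pair.

Let $m\ge1$. Form the partitions $\mathcal D_j$ of $A\cup B$ using the order in the definition of depth. Let $E$ be the set of pairs in $A\times B$ at distance at most $R-m\rho$.

We construct sets $\emptyset=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_h$. Write $E_j$ for the set of pairs in $E$ disjoint from $Z_j$, and $V_j$ for the set of their endpoints. We maintain two properties, both trivial for $j=0$:

(i) each pair in $E_j$ lies within one member of $\mathcal D_j$;

(ii) points of $V_j$ in different members of $\mathcal D_j$ are more than $\rho$ apart.

Let $I\in\mathcal D_j$ have halves $I'$ and $I''$. The rectangles
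$$(A\cap V_j\cap I',\ B\cap V_j\cap I'')\quad\text{and}\quad(A\cap V_j\cap I'',\ B\cap V_j\cap I')$$
are separated by the order, so they have depth at most $m-1$. By induction, some $Z_I\subseteq V_j\cap I$ of cost at most $2T(2h)^{m-1}$ meets all their pairs at distance at most $R-(m-1)\rho$. By (ii), the union of the $Z_I$ over all $I\in\mathcal D_j$ also has cost at most $2T(2h)^{m-1}$. Add this union to $Z_j$ to obtain $Z_{j+1}$.

Every pair in $E_j$ that is split by $\mathcal D_{j+1}$ now meets $Z_{j+1}$, so (i) holds for $j+1$.

Suppose (ii) fails for $j+1$, for points $z,z'\in V_{j+1}$ with $d(z,z')\le\rho$. By (ii) for $j$, they lie in the two halves of one $I\in\mathcal D_j$. The point $z'$ belongs to a pair in $E_{j+1}$, and by (i) this pair lies entirely in the half containing $z'$. Let $w$ be the member of this pair that lies in $B$ if $z\in A$, and in $A$ if $z\in B$. Then $z$ and $w$ form a pair of one of the two displayed rectangles, and
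$$d(z,w)\le d(z,z')+d(z',w)\le\rho+(R-m\rho).$$
So $z$ or $w$ lies in $Z_I$. This is impossible, as both lie in $V_{j+1}$.

Finally, $E_h=\emptyset$ by (i), and $Z_h$ has cost at most $h\cdot2T(2h)^{m-1}$. This proves the claim.

Now order $X$ by height and form its partitions $\mathcal D_j$. We construct $X=W_0\supseteq\dots\supseteq W_h$ so that points of $W_j$ in different members of $\mathcal D_j$ are more than $\rho$ apart.

For $I\in\mathcal D_j$ with lower half $I'$ and upper half $I''$, the rectangle $(W_j\cap I',W_j\cap I'')$ has depth at most $D$ by Lemma 7. The claim gives a subset of $W_j\cap I$, of cost at most $T(2h)^D$, that meets all its pairs at distance at most $R-D\rho=\rho$. Remove these subsets from $W_j$ to obtain $W_{j+1}$. They are pairwise more than $\rho$ apart, so $W_j\setminus W_{j+1}$ has cost at most $T(2h)^D$.

The partition into singletons shows that $W_h$ has cost at most $1$. Thus $X$ has cost at most $hT(2h)^D+1\le T(2h)^{D+1}$. ∎

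## 5. Close curves usually have a small gap

To combine Lemmas 6 and 8, we need close points to have a small gap. This can fail where their curves are nearly horizontal or nearly vertical, but few codes have many such stretches.

Let $M=n+\Delta$ with $k\le\Delta\le n$, and put
$$L=\lfloor\Delta/8\rfloor,\qquad R=\Delta/200.$$
Since $\Delta\ge k\ge2000$, we have $L\ge0.12\Delta$ and $R+1\le L/20$.

A *window* is an interval $[jL,(j+1)L]\subseteq[0,M]$ with $j$ an integer. It is *flat* for $p$ if $x_p$ or $y_p$ increases by at most $R$ across it. Call $p$ *exceptional* if it has at least 20 flat windows.

The *type* of a non-exceptional point $p$ is the list of its flat windows, together with the value of $\lfloor x_p\rfloor$ at the left end of each. There are at most $(M(M+1)+1)^{19}\le(M+1)^{38}$ types.

**Lemma 9.**

(a) *At most $(M+1)^{21}2^n$ codes can be codes of exceptional points.*

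(b) *Let $p,q$ be non-exceptional points of the same type in one clock, with $p$ lower than $q$. If $d(p,q)\le R$, then $g(p,q)\le\Delta/2$.*

*Proof.* (a) Among the $L$ increments of the code in a flat window, one of the symbols $0,1$ occurs at most $R+1\le L/20$ times. By the binary entropy bound, the number of such strings is at most $2\cdot2^{0.29L}\le2^{L/2}$. Choose the first entry of the code, then 20 flat windows, and then the increments. The number of possibilities is at most
$$(M+1)\,M^{20}\,2^{M-10L}\le(M+1)^{21}2^n.$$

(b) Write $\theta=\theta_{pq}$ and
$$\xi=\phi_q(\theta)-\phi_p(\theta),\qquad\zeta=\phi_p(\theta+\pi)-\phi_q(\theta+\pi).$$
Both are at least $1$, and $\min(\xi,\zeta)\le R$ by Lemma 4(a). Let $t_p=\phi_p(\theta)+\phi_p(\theta+\pi)$, and define $t_q$ likewise. Then $t_q-t_p=\xi-\zeta$. We claim that $|t_q-t_p|<3L$.

If $t_p\le t_q$, then for all $t\in[t_p,t_q]$,
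$$y_q(t)\le y_q(t_q)\le y_p(t_p)-1\le y_p(t)-1.$$
In addition, $y_p(t_q)\le y_q(t_q)+R<y_p(t_p)+R$.

If $t_q\le t_p$, the same reasoning gives $x_p\le x_q-1$ throughout $[t_q,t_p]$, and $x_q(t_p)<x_q(t_q)+R$.

In either case, on the interval $J$ between $t_p$ and $t_q$ we have $|x_p-x_q|\ge1$, and one coordinate of one of the two curves increases by less than $R$.

Suppose $|J|\ge3L$. Then $J$ contains a translate of a window by a multiple of $M$. By (3), that window is flat for $p$ or for $q$, and $|x_p-x_q|\ge1$ at its left end. This contradicts the equality of types, and proves the claim.

Therefore
$$g(p,q)<\xi+\zeta+2=|\xi-\zeta|+2\min(\xi,\zeta)+2<3L+2R+2\le4L\le\Delta/2.\qquad∎$$

## 6. Changing the clock without forgetting the curve

The clocks of smaller period supplied by Lemma 8 need not resemble the original clock. The next lemma repairs this. Its part (b) applies even to points in different parts of the partition.

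**Lemma 10.** *Let $1\le M'<M$ be integers and put $r=(M-M')/k$. Suppose $X$ is partitioned into parts, each having a given clock $\phi$ of period $M$ and also some clock of period $M'$. Then we can assign to each $p\in X$ a function $\phi'_p$ and one of at most $(2M+1)^{2k}$ labels so that:*

(a) *on the points of any one part with any one label, $\phi'$ is a clock of period $M'$;*

(b) *any $p,q\in X$ with the same label satisfy $d(p,q)\le\max\{1,\ d'(p,q)+r\}$, where $d$ and $d'$ are the distances defined by $\phi$ and $\phi'$.*

*Proof.* On each part choose a clock $\psi$ of period $M'$. Replace $\psi_p$ on $[0,2\pi]$ by $\max(\psi_p,\phi_p-kr)$, and extend by $\psi_p(\theta+2\pi)=\psi_p(\theta)+M'$. This preserves (1) and the values at $0$ and $2\pi$, so $\psi$ is still a clock.

The continuous function $s_p=\phi_p-\psi_p$ now satisfies $s_p(0)=0$, $s_p(2\pi)=kr$, and $s_p\le kr$ on $[0,2\pi]$. For $0\le j<k$, let $\tau^p_j$ be the first $\theta\ge0$ with $s_p(\theta)=jr$. Extend to all integers $j$ by $\tau^p_{j+k}=\tau^p_j+2\pi$. This sequence is strictly increasing, and for every $j$,
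$$s_p(\tau_j^p)=jr,\qquad s_p\le(j+1)r\ \text{ on }[\tau^p_j,\tau^p_{j+1}].$$

Let $j_p(\theta)$ be the index $j$ with $\tau_j^p\le\theta<\tau^p_{j+1}$, and define
$$\phi'_p(\theta)=\min\{\psi_p(\theta),\ \phi_p(\theta)-r\,j_p(\theta)\}.$$
At each $\tau_j^p$, the value and both one-sided limits of $\phi_p'$ equal $\psi_p(\tau_j^p)$. Hence $\phi'_p$ is continuous and nondecreasing. It satisfies $\phi_p'(0)=0$ and $\phi'_p(\theta+2\pi)=\phi'_p(\theta)+M'$. Also,
$$r\,j_p(\theta)\le\phi_p(\theta)-\phi'_p(\theta)\le r\,j_p(\theta)+r.\tag{4}$$

The *label* of $p$ is the list of states $(\sigma_p(\tau_j^p))_{0\le j<k}$, computed from $\phi_p$. It consists of $2k$ integers in $[0,2M]$.

Suppose that $p,q$ have the same label, and that $\theta,\theta'$ satisfy
$$\phi_q(\theta')\ge\phi_p(\theta)+1,\qquad\phi_p(\theta+\pi)\ge\phi_q(\theta'+\pi)+1.\tag{5}$$
We claim that
$$j_p(\theta)=j_q(\theta'),\qquad j_p(\theta+\pi)=j_q(\theta'+\pi).\tag{6}$$

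To see this, let $\gamma,\gamma'$ be any reals with $\sigma_p(\gamma)=\sigma_q(\gamma')$. If $\theta\ge\gamma$ and $\theta'<\gamma'$, then
$$\phi_q(\theta')\le\phi_q(\gamma')<\phi_p(\gamma)+1\le\phi_p(\theta)+1,$$
contrary to (5). Similarly, $\theta<\gamma$ and $\theta'\ge\gamma'$ contradict the second inequality in (5). So $\theta\ge\gamma$ if and only if $\theta'\ge\gamma'$.

By equality of labels and periodicity, this applies to $(\gamma,\gamma')=(\tau_j^p,\tau_j^q)$ and to $(\gamma,\gamma')=(\tau^p_j-\pi,\tau^q_j-\pi)$, for every integer $j$. This proves (6).

For (a), let $p,q$ have the same part and label, and let $\theta$ be a direction of $(p,q)$. Then (5) holds with $\theta'=\theta$, so $j_p(\theta)=j_q(\theta)$. Both terms in the minimum defining $\phi'$ therefore increase by at least $1$ on passing from $p$ to $q$.

For (b), we may assume $\delta=d(p,q)\ge1$. After possibly interchanging $p$ and $q$, there is a $t$ with $x_q(t)-x_p(t)=y_p(t)-y_q(t)=\delta$. That is, for some $\theta,\theta'$,
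$$\phi_q(\theta')-\phi_p(\theta)=\phi_p(\theta+\pi)-\phi_q(\theta'+\pi)=\delta.$$
By (6) and (4), both differences are at least $\delta-r$ when $\phi$ is replaced by $\phi'$. Lemma 4(a) gives $d'(p,q)\ge\delta-r$. ∎

## 7. Proof of Theorem B

A *$(\Delta,K)$-system* on $X$ is a partition of $X$ into *blocks*, with a clock of period $M=n+\Delta$ on each block, such that every subset of $X$ of diameter at most $\Delta/k$ meets at most $K$ blocks.

Suppose $\Delta\ge k$. By Lemma 4, the points with a given code meet at most $K$ blocks, and each block contains at most one of them. Thus
$$\text{each code is shared by at most $K$ points of $X$.}\tag{7}$$

Put
$$Q=2(2n+1)^{41}\,(6n)^{D+1}\,(4n+1)^{2k}.$$
Since $D$ and $k$ are $O(\log n)$, we have $Q=2^{O(\log^2n)}$.

**Proposition 11.** *Let $k\le\Delta\le n$ and $\Delta'=\Delta-\lfloor\Delta/4\rfloor$. If $X$ has a $(\Delta,K)$-system, then after deleting at most $K(2n+1)^{21}2^n$ points, the remaining set has a $(\Delta',KQ)$-system.*

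*Proof.* Put $M=n+\Delta$, $M'=n+\Delta'$ and $\rho=\Delta/k$. Then $\rho\ge1$, and $(D+1)\rho=\Delta/200=R$, so the values of $R$ in Sections 4 and 5 agree.

Delete the exceptional points. By Lemma 9(a) and (7), there are at most $K(2n+1)^{21}2^n$ of them.

Let $Y$ consist of the remaining points of one block and one type. By Lemma 9(b), a homogeneous rectangle in $Y$ with a pair at distance at most $R$ has gap $g\le\Delta/2$. Hence
$$(M+n+g)/2\le n+3\Delta/4\le M'.$$
By Lemma 6, one of its sides has cost at most $2(M+1)^3$. By Lemma 8, $Y$ has cost at most $2(M+1)^3(6n)^{D+1}$.

Partition every such $Y$ accordingly. We obtain a partition of all the remaining points into parts, each of which has its old clock and also a clock of period $M'$. A set of $d$-diameter at most $\rho$ meets at most $K$ blocks, and hence at most $K(M+1)^{38}$ of the sets $Y$. So it meets at most
$$K_1=2K(M+1)^{41}(6n)^{D+1}$$
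parts.

Apply Lemma 10 to this partition. The new blocks are the sets of points with a given part and label, equipped with the clocks $\phi'$.

Let $S$ have $d'$-diameter at most $\Delta'/k$. By Lemma 10(b), the points of $S$ with any one label form a set of $d$-diameter at most
$$\max\Big\{1,\ \frac{\Delta'}k+\frac{\Delta-\Delta'}k\Big\}=\rho.$$
They therefore meet at most $K_1$ parts, and so at most $K_1$ new blocks. Summing over labels, $S$ meets at most $(2M+1)^{2k}K_1\le KQ$ new blocks. ∎

*Proof of Theorem B.* By Corollary 3, $P$ is a union of at most $2\ell(2n+1)^2$ sets with clocks of period $2n$. It suffices to show that each such set $X$ has $|X|\le2^{n+O(\log^3n)}$.

If $n<2k$, Lemma 4 gives $|X|\le(2n+1)2^{n+2k}$, which is enough.

Otherwise, regard $X$ as an $(n,1)$-system with a single block, and apply Proposition 11 as long as $\Delta\ge2k$. Each step gives $k\le\Delta'\le4\Delta/5$. After $m\le4\log n$ steps we reach a $(\Delta,Q^m)$-system with $k\le\Delta<2k$.

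By (7), the final system has at most $Q^m(2n+1)2^{n+2k}$ points. Adding the deleted points gives
$$|X|\le Q^m(2n+1)2^{n+2k}+m\,Q^m(2n+1)^{21}2^n=2^{n+O(\log^3n)}.$$
None of the implied constants depends on $\ell$. ∎

## 8. Pseudo-configurations

A *simple allowable sequence* on a finite set $P$ is a sequence of linear orders, leading from one order to its reverse by swaps of adjacent elements, in which every pair is swapped exactly once. A subset is in *convex position* if each of its elements is its first or last element in one of these orders. This is the combinatorial model for the pseudo-configurations studied in [7], where the bound $2^{n+O(\sqrt{n\log n})}$ was proved.

**Theorem C.** *A simple allowable sequence with no $n$ elements in convex position has at most $2^{n+O(\log^3n)}$ elements.*

*Proof.* Assign increasing times in $(0,\pi)$ to the swaps. Say that $p$ is lower than $q$ if $p$ precedes $q$ initially, and let $\theta_{pq}$ be the time of their swap. Give $(p,q)$ the directions $\theta_{pq}+2\pi\mathbb Z$, and give $(q,p)$ the directions $\theta_{pq}+\pi+2\pi\mathbb Z$.

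Let $<_\gamma$ be the order at time $\gamma$, extended so that adding $\pi$ to $\gamma$ reverses it. Then (G1) holds.

If $\gamma$ is a direction of $(p,p')$, say that $q$ is to the left of $pp'$ when $q$ follows both elements at time $\gamma$, and to the right when it precedes both. In the first case, the order just after $\gamma$ has $p'<p<q$. During the next half-turn, $q$ swaps first with $p$ and then with $p'$. This is (G2).

There are no collinear triples. In Lemma 2, read "the line $pq$ is parallel to $(\cos\theta,\sin\theta)$" as "$\theta$ is a direction of $(p,q)$ or $(q,p)$". Sections 2–7 used the plane only through these notions, so the proof applies with $\ell=3$. ∎

Dobbins, Holmsen and Hubard [4] reduced the Erdős–Szekeres problem for non-crossing convex bodies to the problem for pseudo-configurations. As in [7], Theorem C therefore gives the same bound for families of convex bodies in which any two share at most two boundary points and any three are in convex position.
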